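# A 1.82-Approximation Algorithm for Steiner Forest

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 1.82-approximation algorithm for Steiner forest, improving on the ratio 1.994.

## 1 Introduction

Steiner forest is one of the basic problems of network design. An instance consists of an undirected graph with nonnegative edge costs and a list of pairs of vertices. The task is to find a cheapest set of edges that connects the two vertices of every pair.

The problem is NP-hard to approximate within 96/95 [CC08]. The moat-growing algorithm of Agrawal, Klein and Ravi [AKR95] and Goemans and Williamson [GW95] is a 2-approximation, as is iterative rounding [Jai01]. This ratio stood for three decades, until Ahmadi, Gholami, Hajiaghayi, Jabbarzade and Mahdavi [AGH+25] obtained $2-10^{-11}$. Gupta and Traub [GT25] simplified their approach and reached 1.994, the best ratio known to us.

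Much more is known in special cases. For Steiner tree, Zelikovsky [Zel93] first beat 2 with the ratio 11/6, and later work reached $\ln 4+\epsilon$ [BGRS13]. Planar Steiner forest has an approximation scheme [BHM11]. It has remained open whether general Steiner forest admits a ratio in the range of the Steiner tree algorithms, even 11/6. We show that it does.

**Theorem 1.1.** *There is a deterministic polynomial-time algorithm that computes a Steiner forest of cost at most 1.82 times the optimum.*

The exponent of the running time is a very large constant. The analysis compares with the integral optimum and gives no new integrality gap for a cut relaxation.

### 1.1 Algorithm

Our approach resembles the plan that Karlin, Klein and Oveis Gharan [KKO21], building on [OSS11], used for metric TSP. They sample from a maximum entropy distribution with marginals given by a linear program, and then apply the classical completion step. Their analysis concentrates on cuts that the optimum crosses the minimum possible number of times. Local events of constant probability lower the completion cost on those cuts, while the other cuts have slack.

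Here the sampled objects are connected subgraphs called *pieces*, and the completion step is moat growing. The objects in the following outline are defined in Sections 2 and 3.

**Algorithm 1.**

1. Run moat growing, and attribute each growing moat to one terminal.
2. Solve the linear program (3), which fractionally partitions the terminals among pieces. Let $z$ be the solution.
3. Sample pieces with marginals $z/4$. Buy them, and delete the edges of the forest from Step 1 that are no longer needed.
4. Separately, sample pieces with marginals $4z/5$. Buy and contract them, and run moat growing again, forcing each piece to grow for a prescribed time.
5. Output the cheaper of the two solutions.

We use the idea of negatively dependent sampling from [KKO21] but none of its theorems. Our distribution is a much simpler strongly Rayleigh distribution than theirs.

### 1.2 New Techniques

#### 1.2.1 Decomposing a Tree into Thin Trees

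Steiner tree algorithms split the optimum into components with few terminals [BD97], which they then select greedily [Zel96] or sample from a linear program [BGRS13]. In a forest, terminals stop growing at different times, so the savings of adjacent components need not add up. The algorithms of [AGH+25, GT25] address this by extending the growth of the moats.

We instead show that every tree splits, at a $1+\epsilon$ factor in cost, into one main tree and other trees whose *total diameter* is an $\epsilon$ fraction of the cost (Theorem 4.3). Each of the other trees can then afford a moat of its own, so it does not depend on its neighbors. The trees may contain any number of terminals, but they can be found by a dynamic program over cuts defined by a few balls. Guessing the edges of the optimum in a chain of cuts, and doing so recursively, is an idea from work on orienteering and path TSP [BCK+07, TV19, TVZ22].

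#### 1.2.2 Comparing Two Runs of Moat Growing

The main tree may be unable to afford a moat. In that case we want to stop growing around it once its pairs are connected. This is related to the autarkic pairs of [AGH+25, GT25], whose analyses also distinguish the moats that the optimum crosses exactly once.

Stopping some moats makes others grow longer. Lemma 6.3 bounds this effect by a potential on the edges of the optimum. It allows a single piece to earn credit both for merging moats and for stopping them.

#### 1.2.3 Sampling with Exclusions

The pieces that are expensive in Step 3 are those with a long-lived leading pair. We never sample two pieces with the same leading pair. Thus, when Step 3 performs badly, negative dependence makes Step 4 cover more terminals at the same expected cost.

## 2 Preliminaries

### 2.1 Notation

Fix a small constant $\epsilon>0$. The constants in $O(\epsilon)$ are absolute.

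We work in a finite metric space $(V,c)$ with positive distances between distinct points, and assume that the pairs are disjoint. To achieve this, contract the edges of cost zero and discard the pairs that become trivial. Replace each occurrence of a vertex in a pair by a new leaf attached to that vertex. Give the new edges a total cost of $\epsilon$ times the largest distance within a pair, and take the metric closure. This loses a factor of at most $1+\epsilon$.

The vertices in the pairs are *terminals*. A set *separates* a pair if it contains exactly one of its terminals. We write $\delta(S)$ for the set of edges with exactly one end in $S$. Diameters are always measured in the metric.

Fix an optimum forest, of cost $\mathrm{OPT}$. The letter $O$ denotes one of its trees.

### 2.2 Moat Growing

A *run* maintains a partition of $V$ into *clusters* as time $s$ increases from 0. The initial clusters are the components of $(V,H_0)$ for some edge set $H_0$. At each time some clusters are *active*, including all clusters that separate a pair.

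Let $\rho_s(v)$ be the total time before $s$ during which $v$ was in an active cluster. When $\rho_s(u)+\rho_s(v)=c(u,v)$ for $u,v$ in different clusters, the run selects $uv$ and merges the two clusters. It ends when no cluster is active. Statements about time $s$ refer to the state after all merges at that time.

The *load* of an edge $e$ is the integral over time of the number of active clusters $S$ with $e\in\delta(S)$. It is at most $c(e)$, with equality for selected edges.

Given an edge set $H\supseteq H_0$, the *groups* at time $s$ are obtained by merging clusters that are joined by edges of $H$. The next lemma is the degree argument of [AKR95, GW95].

**Lemma 2.1.** *Let $k(s)$ be the number of groups containing an active cluster at time $s$. In polynomial time we can find a set $F$ of selected edges such that $H\cup F$ is feasible and $c(F)\le 2\int_0^\infty k(s)\,ds$.*

*Proof.* Scan the selected edges in order, discarding each edge whose ends are connected by $H$ and earlier edges. Let $F$ be a minimal subset of the remaining edges such that $H\cup F$ is feasible.

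The edges of $F$ selected after time $s$ form a forest on the groups at time $s$. A group with no active cluster separates no pair, so by minimality it is not a leaf of this forest. Hence the groups with an active cluster have total degree at most $2k(s)$. This bounds the rate at which the load of $F$ increases. ∎

### 2.3 The Reference Run

The *reference run* starts from singletons, and a cluster is active exactly when it separates a pair. The *lifetime* of a pair is the first time its terminals are in the same cluster. Order the pairs by nonincreasing lifetime, breaking ties arbitrarily.

The *owner* of an active cluster is its terminal from the first pair that it separates. If $v$ is an owner at time $s$, it is an owner at all earlier times. Indeed, a terminal of an earlier pair that once shared a cluster with $v$ would still be in that cluster at time $s$, and would still be separated from its mate.

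Thus each terminal $v$ is an owner during an interval $[0,\tau_v)$, where $\tau_v>0$. Put $Y=\sum_v\tau_v$.

### 2.4 Cuts of the Optimum

An *$O$-cut at time $s$* is a cluster of the reference run that separates a pair of $O$. It is *tight* if exactly one edge of $O$ leaves it, and *loose* otherwise. It is *foreign* if its owner is not in $O$.

Let $X_1(O)$, $X_2(O)$ and $Z(O)$ be the integrals over time of the numbers of tight, loose and foreign $O$-cuts. Let $X_1,X_2,Z$ be their sums over $O$. Summing loads over the edges of $O$ gives

$$X_1(O)+2X_2(O)\le c(O).\tag{1}$$

Moreover, $\sum_{v\in O}\tau_v=X_1(O)+X_2(O)-Z(O)$. Hence $\sum_{v\in O}\tau_v\le c(O)$, and

$$Y\le \mathrm{OPT}-X_2-Z.\tag{2}$$

## 3 Overview of Proof

### 3.1 Pieces and the Linear Program

Extend $V$ to a metric space $V^+$ by attaching to each terminal $v$ a new leaf $v^+$ at distance $\epsilon\tau_v$. Let $\mathcal F_h$ be the family of subsets of $V^+$ that are Boolean combinations of at most $h$ closed balls. For fixed $h$, this family can be listed in polynomial time.

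**Definition 3.1 (Thin graph).** A graph $W$ on a subset of $V^+$ is *$h$-thin* if there is a chain $\emptyset=S_0\subset S_1\subset\dots\subset S_m=V^+$ in $\mathcal F_h$ such that each $\delta(S_i)$ contains at most $h$ edges of $W$, and each $S_i\setminus S_{i-1}$ contains at most $h$ vertices of $W$.

We take $h$ to be the constant of Theorem 4.3 for $\eta=\epsilon^2$.

**Definition 3.2 (Piece).** A *piece* $P$ consists of:

- a connected $h$-thin graph $W_P$;
- a nonempty set $U_P$ of terminals, with $v^+\in V(W_P)$ for each $v\in U_P$;
- a set $L_P\subseteq V(W_P)$ of at most $4/\epsilon$ points, possibly empty;
- a radius $r_P$, which is either a distance in $V^+$ or one of the numbers $\tau_v$.

The piece *reaches* a pair if both its terminals are within distance $r_P$ of $L_P$. It is *led by* a pair $p$ if $p\subseteq U_P$ and $p$ is the first pair that meets $U_P$.

We associate three numbers with a piece.

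- Let $\tau_P=\max_{v\in U_P}\tau_v$.
- Let $\gamma_P=2\tau_P-\tau_u-\tau_{u'}$ if $P$ is led by $\{u,u'\}$. If no pair leads $P$, let $\gamma_P=2\tau_P$.
- For $v\in U_P$, call a time $s\in[r_P,\tau_v)$ *missed* if the reference cluster of $v$ at time $s$ separates a pair that $P$ does not reach. Let $f_P$ be the measure of the missed times, summed over $v\in U_P$.

The linear program is

$$
\begin{aligned}
\min\quad&\sum_P z_P\Big(\tfrac{13}{30}c(W_P)+\tfrac16\gamma_P+\tfrac8{15}(r_P+f_P)\Big)\\
\text{s.t.}\quad&\sum_{P:\,v\in U_P}z_P=1\quad\text{for every terminal }v,\qquad z\ge0.
\end{aligned}\tag{3}
$$

**Theorem 3.3 (LP Theorem).** *An optimum solution of (3) with polynomial support can be computed in polynomial time. Its value is at most $(\frac{13}{30}+O(\epsilon))\mathrm{OPT}+\frac7{10}Z$.*

For a set $\mathcal S$ of pieces, write $U(\mathcal S)=\bigcup_{P\in\mathcal S}U_P$.

**Theorem 3.4 (Payment Theorem).** *Given $\mathcal S$, we can compute in polynomial time feasible solutions $A(\mathcal S)$ and $B(\mathcal S)$ with*

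$$c(A(\mathcal S))\le\sum_{P\in\mathcal S}\big(c(W_P)+2\tau_P\big)+2\sum_{v\notin U(\mathcal S)}\tau_v,\tag{4}$$

$$c(B(\mathcal S))\le\sum_{P\in\mathcal S}\big(c(W_P)+2r_P+2f_P\big)+2\,\mathrm{OPT}+2X_2-2\sum_{v\in U(\mathcal S)}\tau_v.\tag{5}$$

Fix the solution $z$ from Theorem 3.3. For a terminal $v$, let $a_v\in[0,1]$ be the total $z$-value of the pieces led by the pair of $v$. Define

$$g_t(a)=(1-ta)e^{-t(1-a)}.$$

**Lemma 3.5 (Sampling).** *For $t\in[0,1]$ there is a distribution $\mu_t$ on sets of pieces such that $\Pr[P\in\mathcal S]=tz_P$ for every piece $P$, and $\Pr[v\notin U(\mathcal S)]\le g_t(a_v)$ for every terminal $v$.*

Sections 4, 5 and 6 prove Theorem 3.3, Lemma 3.5 and Theorem 3.4, respectively. We first deduce the main theorem.

### 3.2 Proof of Theorem 1.1

Let $\alpha$ be the expectation of the right side of (4) under $\mu_{1/4}$. Let $\beta$ be the expectation of the right side of (5) under $\mu_{4/5}$. By the definition of $\gamma_P$,

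$$\sum_P2z_P\tau_P=\sum_Pz_P\gamma_P+\sum_va_v\tau_v.$$

Lemma 3.5 therefore gives

$$\alpha\le\tfrac14\sum_Pz_P\big(c(W_P)+\gamma_P\big)+\sum_v\tau_v\Big(\tfrac{a_v}4+2g_{1/4}(a_v)\Big),$$

$$\beta\le\tfrac45\sum_Pz_P\big(c(W_P)+2r_P+2f_P\big)+2\,\mathrm{OPT}+2X_2-2\sum_v\tau_v\big(1-g_{4/5}(a_v)\big).$$

In the combination $\frac23\alpha+\frac13\beta$, the sums over pieces add up to the objective of (3). By Theorem 3.3,

$$\tfrac23\alpha+\tfrac13\beta\le\big(\tfrac{11}{10}+O(\epsilon)\big)\mathrm{OPT}+\tfrac7{10}Z+\tfrac23X_2+\sum_v\tau_v\psi(a_v),$$

where

$$\psi(a)=\tfrac a6+\tfrac43g_{1/4}(a)+\tfrac23g_{4/5}(a)-\tfrac23.$$

The derivative $g_t'(a)=-t^2ae^{-t(1-a)}$ is nonincreasing on $[0,1]$, so $\psi$ is concave there. Direct evaluation gives

$$\psi(\tfrac12)=\tfrac76e^{-1/8}+\tfrac25e^{-2/5}-\tfrac7{12}<0.7144,\qquad -0.014<\psi'(\tfrac12)<0<\psi'(0.45).$$

So the maximum of $\psi$ is attained in $[0.45,0.5]$, and it is at most $0.7144+0.05\cdot0.014<0.716$. Using (2),

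$$
\begin{aligned}
\min\{\alpha,\beta\}&\le\big(1.1+O(\epsilon)\big)\mathrm{OPT}+0.7Z+\tfrac23X_2+0.716\,(\mathrm{OPT}-X_2-Z)\\
&\le\big(1.816+O(\epsilon)\big)\mathrm{OPT}.
\end{aligned}
$$

By Lemma 5.1 below, we can deterministically find solutions of cost at most $\alpha$ and at most $\beta$. Choosing $\epsilon$ small enough proves the theorem. ∎

## 4 Thin Trees and the Linear Program

In this section we prove Theorem 3.3.

### 4.1 Segments

A *ported tree* is a tree $T$ on a subset of $V^+$, with at least one edge and with one or two distinguished vertices, called its *ports*.

**Definition 4.1 (Segment).** A *segment* of $T$ is a subtree $Q$ with at least one edge, such that at most two of its vertices are ports of $T$ or are incident to edges of $T$ outside $Q$. These vertices are the ports of $Q$. The segment is *proper* if $Q\ne T$.

A segment of a segment of $T$ is a segment of $T$.

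To *cut out* a segment $Q$, delete its edges and its non-port vertices from $T$. If $Q$ has two ports, join them by a new edge, which costs at most $\operatorname{diam}(Q)$. The result is a tree containing the ports of $T$, and $Q$ becomes a separate ported tree. Edge-disjoint segments can be cut out simultaneously, each keeping the ports it had in $T$.

**Lemma 4.2.** *For every $\theta\in(0,1)$ there is an $h$ with the following property. Every ported tree $T$ has edge-disjoint segments of total diameter at most $\theta c(T)$ such that cutting them out leaves an $h$-thin tree.*

*Proof.* Consider an ordered partition of $V^+$ into *cells*. A *prefix* is the union of an initial sequence of cells. Say that the partition has *width $w$* if every prefix belongs to $\mathcal F_w$ and is crossed by at most $w$ edges of $T$. Call an edge of $T$ *hidden* if both its ends are in the same cell. We start with a single cell and refine repeatedly.

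*The segments of a partition.* Suppose the partition has width $w$, and fix a cell $C$. Mark the ports of $T$ in $C$ and the ends in $C$ of non-hidden edges. This marks at most $2w+2$ vertices.

The hidden edges in $C$ form a forest, and each of its components contains a marked vertex. In each component, take the smallest subtree containing the marked vertices, and also mark its vertices of degree at least three. Now at most $4w+4$ vertices of $C$ are marked.

Split the forest at the marked vertices. Each part contains one or two marked vertices, and there are at most $4w+4$ parts with two. For each marked vertex, unite all parts in which it is the only marked vertex. This partitions the hidden edges in $C$ into at most $N=8w+8$ segments.

Cutting out these segments in all cells leaves only marked vertices, and adds edges only inside cells. The resulting tree is $(4w+4)$-thin. If the segments have total diameter at most $\theta c(T)$, we stop.

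*Refinement.* Otherwise, put $K=\lceil2N/\theta\rceil$. Let $c_C$ be the cost of the hidden edges in a cell $C$. For each segment $Q$ in $C$, choose a vertex $o_Q$ of $Q$ at distance $\operatorname{diam}(Q)$ from another vertex of $Q$. Call a ball around $o_Q$ *good* if at most $K$ hidden edges of $C$ cross it.

An edge $e$ crosses the balls around $o_Q$ for a set of radii of measure at most $c(e)$. Hence the radii of the balls that are not good have measure at most $c_C/K$. Every ball of radius less than $\operatorname{diam}(Q)$ is crossed by an edge of $Q$. So the edges of $Q$ that cross a good ball around $o_Q$ have total cost at least

$$\operatorname{diam}(Q)-c_C/K.\tag{6}$$

The good balls around $o_Q$ are nested and divide $V^+$ into ordered shells. Give each point of $C$ the vector of its shell indices, with one coordinate for each segment in $C$. Split $C$ according to these vectors, and order the new cells lexicographically. Do this for every cell.

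A new prefix ending within $C$ is a Boolean combination of two old prefixes and at most $2N$ good balls. An edge crossing it either crosses one of the two old prefixes, or was hidden in $C$ and crosses one of these balls. The new partition therefore has width $2w+2NK$.

By (6), the refinement reduces the cost of the hidden edges by more than $\theta c(T)-Nc(T)/K\ge\theta c(T)/2$. We thus stop after at most $2/\theta$ refinements, and the final width is bounded in terms of $\theta$. ∎

### 4.2 The Decomposition

A *decomposition* of $T$ is obtained by repeatedly cutting out segments, either from $T$ or from trees cut out earlier, so that every tree keeps at least one edge. What remains of $T$ itself is the *main tree*. The *overhead* is the total diameter of the segments, each measured when it is cut out.

**Theorem 4.3.** *For every $\eta\in(0,1)$ there is an $h$ such that every ported tree $T$ has a decomposition into $h$-thin trees with overhead at most $\eta c(T)$. In particular:*

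1. *the trees cover $V(T)$ and have total cost at most $(1+\eta)c(T)$;*
2. *the trees other than the main tree have total diameter at most $\eta c(T)$;*
3. *the main tree contains the ports of $T$, and every vertex of $T$ is within distance $\eta c(T)$ of one of its vertices.*

*Proof.* Put $M=1+4/\eta$, and take $h$ from Lemma 4.2 with $\theta=\eta/(8M)$. Call a ported tree *regular* if all its proper segments $Q$ satisfy $c(Q)\le M\operatorname{diam}(Q)$. Segments of regular trees are regular.

A ported tree with at least two edges is the union of two proper segments. To see this, split it at a port if that port is not a leaf, and otherwise split off the edge at that port. Consequently every regular tree $T$ satisfies $c(T)\le2M\operatorname{diam}(T)$.

We first show, by induction on the number of edges, that a regular tree $T$ has a decomposition into $h$-thin trees with overhead at most $\frac\eta2\operatorname{diam}(T)$. The segments from Lemma 4.2 have total diameter at most $\frac\eta4\operatorname{diam}(T)$. In particular, they do not cover all edges of $T$. Cut them out and decompose each by induction. The overhead is at most

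$$\big(1+\tfrac\eta2\big)\tfrac\eta4\operatorname{diam}(T)\le\tfrac\eta2\operatorname{diam}(T).$$

Now let $T$ be arbitrary. While the current tree is not regular, choose a minimal proper segment $Q$ with $c(Q)>M\operatorname{diam}(Q)$. It is regular and has at least two edges. Cut it out and decompose it as above. This has overhead at most $2\operatorname{diam}(Q)$ and reduces the cost of the current tree by at least $(M-1)\operatorname{diam}(Q)$.

These steps have total overhead at most $2c(T)/(M-1)=\frac\eta2c(T)$. Decomposing the final regular tree adds at most $\frac\eta2c(T)$.

For the three consequences, note that cutting out $Q$ increases the total cost by at most $\operatorname{diam}(Q)$. It creates one new tree, whose vertex set only shrinks afterwards. Finally, each vertex it removes is within distance $\operatorname{diam}(Q)$ of a vertex that it leaves in place. ∎

### 4.3 Optimizing over Thin Graphs

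**Lemma 4.4.** *Fix $h$. Given weights $\omega:V^+\to\mathbb Q$ and a nonempty set of required points, we can maximize $\omega(V(W))-c(W)$ in polynomial time over connected $h$-thin graphs $W$ containing the required points.*

*Proof.* We construct the chain of Definition 3.1 together with $W$. A state records a set $S\in\mathcal F_h$, the at most $h$ edges of $W$ in $\delta(S)$, and the partition of these edges according to the components of $W[S]$. It also records whether $W$ is finished.

A transition chooses $S'\supsetneq S$ in $\mathcal F_h$ and a set $X\subseteq S'\setminus S$ of at most $h$ new vertices. The set $X$ must include all required points and all ends of recorded edges that lie in $S'\setminus S$. The transition also chooses edges inside $X$ and edges from $X$ to $V^+\setminus S'$, so that at most $h$ edges cross $S'$ in total. These choices determine the new partition.

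A component with no leaving edge is allowed only if it is the sole component. In that case $W$ is finished, and all later sets $X$ must be empty.

The value of a transition is $\omega(X)$ minus the cost of its new edges. There are polynomially many states and transitions, and they form an acyclic digraph. Paths from the empty state to the finished state with $S=V^+$ describe exactly the admissible graphs, together with their chains. A path of maximum value gives the answer. ∎

### 4.4 Proof of Theorem 3.3

*Solving the program.* By the ellipsoid method [GLS88], it suffices to separate the dual. That is, given numbers $\pi_v$, we must find a piece maximizing $\pi(U_P)$ minus its coefficient in (3).

Enumerate $L_P$, $r_P$, the first pair $p$ meeting $U_P$, the set $U_P\cap p$, and a terminal $w\in U_P$ maximizing $\tau_w$. There are polynomially many consistent choices. Each determines $\gamma_P$ and, for every terminal $v$, the amount $f_v$ that $v$ would contribute to $f_P$.

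Require the points of $L_P$ and the leaves $v^+$ for $v\in(U_P\cap p)\cup\{w\}$. Any other terminal $v$ may join $U_P$ if its pair comes after $p$ and $\tau_v\le\tau_w$. Give the leaf of such a terminal weight $\frac{30}{13}\max\{0,\pi_v-\frac8{15}f_v\}$, and give all other points weight zero. Lemma 4.4 now finds the best piece for this choice.

*Bounding the value.* We construct an integral solution, one tree $O$ at a time. Let $T$ be $O$ together with the edges $vv^+$ for its terminals. By Section 2.4, $c(T)\le(1+\epsilon)c(O)$.

Let $\{u,u'\}$ be the first pair of $O$, and make the leaves of $u$ and $u'$ the ports of $T$. Apply Theorem 4.3 with $\eta=\epsilon^2$. Assign each terminal $v$ of $O$ to one tree containing $v^+$, using the main tree whenever possible. Each tree with an assigned terminal becomes a piece, with $U_P$ the set of its assigned terminals. The graphs of these pieces cost at most $(1+O(\epsilon))c(O)$ in total.

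For a piece other than the main one, set $L_P=\emptyset$ and $r_P=\tau_P$. Then $f_P=0$ and $\gamma_P\le2\tau_P$. A tree containing $v^+$ and another point has diameter at least $\epsilon\tau_v$. Hence these pieces satisfy

$$\sum_P\tau_P\le\frac1\epsilon\sum_P\operatorname{diam}(W_P)\le\epsilon c(T).$$

For the main piece, let $L_P$ be a maximal subset of $V(W_P)$ with pairwise distances greater than $\epsilon c(T)$. There is a closed walk through $L_P$ of cost at most $2c(W_P)\le4c(T)$, so $|L_P|\le4/\epsilon$. Let $r_P$ be the largest distance from a terminal of $O$ to $L_P$. Then $r_P\le(\epsilon+\epsilon^2)c(T)$, and the piece reaches every pair of $O$.

It remains to bound $f_P$ and $\gamma_P$ for the main pieces. If time $s$ is missed for $v$, then the cluster owned by $v$ separates a pair of another optimum tree $O'$. It is therefore a foreign $O'$-cut. Distinct owners have distinct clusters, so the values $f_P$ of all main pieces sum to at most $Z$.

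Let $\ell$ be the lifetime of $\{u,u'\}$. This pair leads the main piece of $O$, and $\tau_P\le\ell$. Thus

$$\gamma_P\le(\ell-\tau_u)+(\ell-\tau_{u'}).$$

During $[\tau_u,\ell)$, the cluster of $u$ is an $O$-cut owned by a terminal of an earlier pair, so it is foreign. The same holds for $u'$, whose cluster is different. Hence $\gamma_P\le Z(O)$.

Summing over $O$, the value of the solution is at most $(\frac{13}{30}+O(\epsilon))\mathrm{OPT}+(\frac16+\frac8{15})Z$, as claimed. ∎

## 5 Probabilistic Statements

Partition the support of $z$ into *bundles*. The pieces led by the same pair form one bundle, and every other piece is a bundle by itself. All pieces in a bundle have a common assigned terminal, so their $z$-values sum to at most 1.

The distribution $\mu_t$ chooses at most one piece from each bundle, taking $P$ with probability $tz_P$. Different bundles are independent. By subadditivity of entropy, $\mu_t$ has maximum entropy among the distributions with these marginals that choose at most one piece per bundle. In the language of [KKO21], it is a $\lambda$-uniform spanning tree distribution on a star with parallel edges, where each bundle has one extra edge representing no choice.

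*Proof of Lemma 3.5.* The marginals are correct by construction. Fix a terminal $v$. For a bundle $J$, let $y_J$ be the total $z$-value of its pieces with $v\in U_P$. The numbers $y_J$ sum to 1, and the bundle led by the pair of $v$ has $y_J=a_v$. Applying $1-x\le e^{-x}$ to all other bundles gives

$$\Pr[v\notin U(\mathcal S)]=\prod_J(1-ty_J)\le(1-ta_v)e^{-t(1-a_v)}.\qquad∎$$

**Lemma 5.1 (Derandomization).** *For either (4) or (5), we can find in deterministic polynomial time a set $\mathcal S$ for which the right side is at most its expectation under $\mu_t$.*

*Proof.* The term $2\,\mathrm{OPT}+2X_2$ does not depend on $\mathcal S$. The remaining terms are known linear combinations of the indicators of the events $P\in\mathcal S$ and $v\notin U(\mathcal S)$. After fixing the choices in some bundles, we can compute the conditional probabilities of these events exactly, by the product formula above. Fix the bundles one at a time without increasing the conditional expectation. ∎

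## 6 Paying for the Completion

In this section we prove Theorem 3.4. Project each $W_P$, for $P\in\mathcal S$, to $V$ by identifying every $v^+$ with $v$. This preserves connectivity and increases no distance. Let $H$ be the union of the projected graphs, so that $c(H)\le\sum_{P\in\mathcal S}c(W_P)$. A subset of $V$ *contains* a piece if it contains all vertices of the projection.

### 6.1 The First Solution

Obtain $A(\mathcal S)$ by applying Lemma 2.1 to the reference run and $H$.

A group with an active cluster at time $s$ contains a terminal $v$ with $\tau_v>s$. Either $v\notin U(\mathcal S)$, or the group contains a piece $P\in\mathcal S$ with $\tau_P>s$. Therefore

$$k(s)\le|\{v\notin U(\mathcal S):\tau_v>s\}|+|\{P\in\mathcal S:\tau_P>s\}|.$$

Integrating gives (4).

### 6.2 The Second Run

The *second run* starts from the components of $(V,H)$. A cluster is *forced* at time $s$ if it contains a piece $P\in\mathcal S$ with $s<r_P$. It is active if it is forced or separates a pair. Obtain $B(\mathcal S)$ by applying Lemma 2.1 to this run and $H$.

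Let $N_O(s)$ be the number of unforced clusters of the second run that separate a pair of $O$ at time $s$. In this run the groups are the clusters, so

$$c(B(\mathcal S))\le\sum_{P\in\mathcal S}\big(c(W_P)+2r_P\big)+2\sum_O\int_0^\infty N_O(s)\,ds.\tag{7}$$

**Definition 6.1.** At time $s$:

- A pair is *served* if it is reached by some $P\in\mathcal S$ with $r_P\le s$.
- A terminal $v$ is *funded* if $s<\tau_v$ and $v\in U_P$ for some $P\in\mathcal S$ with $s<r_P$.
- A terminal is *live* if it is funded, or if its pair is unserved and separated in the reference run.
- An $O$-cut is *live* if it contains a live terminal of $O$, and *void* otherwise.

We will use three observations.

- A terminal that is live at time $s$ is live at every earlier time.
- A funded terminal owns its reference cluster and lies in a forced cluster of the second run.
- A served pair is not separated in the second run. Indeed, every vertex of the piece reaching it is active throughout $[0,r_P)$. By time $r_P$, its cluster contains all vertices within distance $r_P$ of it.

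Fix an optimum tree $O$. If $S$ is a tight $O$-cut, call the unique edge of $O$ leaving $S$ its *exit edge*, and call the end of that edge in $S$ its *exit vertex*. Note that $V(O)\cap S$ is one of the two components obtained by deleting the exit edge from $O$.

An edge of $O$ is *discarded* if it is the exit edge of a void tight $O$-cut at some time. For $e\in O$, let

$$m_e(s)=\int_s^\infty\big|\{\text{tight $O$-cuts at time $s'$ with exit edge $e$}\}\big|\,ds'.$$

Call $e$ *free at time $s$* if it is not discarded and $m_e(s)=0$. We will charge the additional growth in the second run to free edges.

**Lemma 6.2.** *Let $x,y\in V(O)$ lie in the same reference cluster $S$ at time $s$. Every edge on the $x$–$y$ path in $O$ is free at time $s$ in each of the following cases:*

1. *$x$ and $y$ are live terminals;*
2. *$\{x,y\}$ is an unserved pair;*
3. *$x$ is a live terminal, $S$ is a tight $O$-cut, and $y$ is its exit vertex.*

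*Proof.* Let $e$ be an edge of the path, and suppose that it is the exit edge of a tight $O$-cut $S'$ at time $s'$. Then $S'$ contains exactly one of $x,y$. Since clusters only merge, $s'<s$ and $S'\subset S$. This proves $m_e(s)=0$. It remains to show that $S'$ is live at time $s'$.

In case 1, both $x$ and $y$ are live at time $s'$. In case 2, the pair is unserved and separated at time $s'$, so again both are live.

In case 3, the path lies inside $S$, so $e$ is not the exit edge of $S$. The component of $O-e$ containing $y$ therefore contains a vertex outside $S$. Since $S'\subset S$, it follows that $S'$ contains $x$, which is live at time $s'$. ∎

### 6.3 Comparing the Runs

Let $F_O(s)$ be the number of funded terminals of $O$ at time $s$, and let $D_O(s)$ be the number of void $O$-cuts.

**Lemma 6.3.** *For every optimum tree $O$,*

$$\int_0^\infty\big(N_O(s)+F_O(s)+D_O(s)\big)\,ds\le c(O)+X_2(O).$$

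*Proof.* In this proof $\rho_s$ refers to the second run. Define

$$\Phi(s)=\sum_{\substack{e=xy\in O\\ e\text{ not discarded}}}\max\{0,\ c(e)-m_e(s)-\rho_s(x)-\rho_s(y)\}.$$

This function is continuous, piecewise linear and nonnegative. The load bound for the reference run gives $m_e(0)\le c(e)$ for every $e\in O$. Also $\sum_{e\in O}m_e(0)=X_1(O)$. Hence

$$\Phi(0)\le c(O)-X_1(O).\tag{8}$$

Fix a time $s$ other than the finitely many breakpoints of the functions involved.

*The rate of change.* Let $I$ be the number of incidences $(K,e)$ in which $K$ is an active cluster of the second run and $e\in\delta(K)$ is free. Call a live tight $O$-cut *late* if its exit vertex lies in an inactive cluster of the second run. Let $b$ be the number of late cuts. We claim that

$$-\Phi'(s)\ge I-b.\tag{9}$$

If a free edge $xy$ joins different clusters of the second run, then $\rho_s(x)+\rho_s(y)<c(x,y)$. Its term in $\Phi$ is positive and decreases at a rate equal to its number of active ends. This accounts for $I$.

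A term can increase only because $m_e$ decreases. Each tight cut with exit edge $e$ contributes rate 1 to this decrease, and the cut is live because $e$ is not discarded. Unless the cut is late, its contribution is cancelled by the growth of $\rho_s$ at its exit vertex. Distinct cuts have distinct exit vertices, so (9) follows.

*Representatives.* Choose a live terminal of $O$ as the *representative* of each live $O$-cut. Choose the owner whenever it is a funded terminal of $O$. Let $n$ be the number of live $O$-cuts, and let $n_{\mathrm{act}}$ be the number of representatives in active clusters of the second run.

All $F_O(s)$ funded terminals of $O$ are representatives and lie in forced clusters. Hence at most $n_{\mathrm{act}}-F_O(s)$ of the clusters counted by $N_O(s)$ contain a representative. If $N'$ of them contain none, then

$$N_O(s)+F_O(s)\le N'+n_{\mathrm{act}}.\tag{10}$$

*Finding incidences.* First let $K$ be one of these $N'$ clusters. It separates a pair $\{x,y\}$ of $O$, say with $x\in K$. This pair is unserved.

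- If $x$ and $y$ lie in the same reference cluster, their path in $O$ is free by case 2 of Lemma 6.2.
- Otherwise $x$ is live. Its path to the representative of its reference cluster is free by case 1.

In both cases the path leaves $K$, which gives an incidence at $K$.

Next let $S$ be a late cut whose representative lies in an active cluster $K$ of the second run. There are at least $b-(n-n_{\mathrm{act}})$ such cuts. The exit vertex of $S$ is not in $K$. By case 3 of Lemma 6.2, the path from the representative to the exit vertex contains a free edge leaving $K$. Both ends of this edge lie in $S$.

All these incidences are distinct. Those of the first kind use distinct clusters without representatives. Those of the second kind use clusters with representatives, and their edges lie inside distinct reference clusters. Thus

$$I\ge N'+b-(n-n_{\mathrm{act}}).$$

Together with (9) and (10), this gives

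$$N_O(s)+F_O(s)+D_O(s)\le-\Phi'(s)+n+D_O(s).$$

Now $n+D_O(s)$ is the total number of $O$-cuts at time $s$, whose integral is $X_1(O)+X_2(O)$. Integrating and applying (8) proves the lemma. ∎

### 6.4 Proof of Theorem 3.4

Only (5) remains. For each $v\in U(\mathcal S)$, choose a piece $P\in\mathcal S$ with $v\in U_P$, and let $O$ be the optimum tree containing $v$. Consider a time $s<\tau_v$ that is not missed for $v$ in $P$.

If $v$ is not funded at time $s$, then $s\ge r_P$. Since the time is not missed, every pair separated by the reference cluster of $v$ is served. Only the owner $v$ could be funded in this cluster, so the cluster is a void $O$-cut.

Thus $v$ is either funded or the owner of a void $O$-cut. Distinct owners have distinct clusters, and therefore

$$\sum_O\int_0^\infty\big(F_O(s)+D_O(s)\big)\,ds\ge\sum_{v\in U(\mathcal S)}\tau_v-\sum_{P\in\mathcal S}f_P.$$

Summing Lemma 6.3 over $O$ now gives

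$$\sum_O\int_0^\infty N_O(s)\,ds\le\mathrm{OPT}+X_2-\sum_{v\in U(\mathcal S)}\tau_v+\sum_{P\in\mathcal S}f_P.$$

Substituting into (7) yields (5). ∎
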